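\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,margin=1.17in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eHK}{e_{\mathrm{HK}}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Spec}{Spec}

\title{Tight closure cannot be computed by an algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct \textit{one} normal hypersurface $R$ over $\Fp$ in which no algorithm decides whether an element lies in the tight closure of an ideal. This gives a negative answer to the question whether tight closure is effectively computable. The problem is already undecidable for ideals generated by a system of parameters and one more element, while it is decidable for parameter ideals. It follows that test exponents in $R$ have no computable bound, that equality of Hilbert--Kunz multiplicities is undecidable, and that tight closure differs from plus closure at a point with residue field $\Fp$. We find the equation of $R$ by the interpolation method which Ajit used to replace a Cartier algebra by a single map.
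\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Tight closure was introduced by Hochster and Huneke \cite{HH90}. Let $R$ be a domain of characteristic $p>0$. An element $z$ lies in the tight closure $I^*$ of an ideal $I$ if there is $b\neq0$ with $bz^q\in I^{[q]}$ for all $q=p^n$. Suppose $R$ is finitely generated over $\Fp$. Then one test element $b$ works for all $I$ and $z$, and each of these containments can be checked with Gr\"obner bases. So $z\notin I^*$ can always be verified in finite time. To verify $z\in I^*$, one needs to know when to stop. Whether tight closure can be computed effectively is a long-standing question; see for instance the open questions in \cite{Hoc04}. An effective bound on the test exponents of \cite{HH00} would give a positive answer.

The answer is positive in several cases. For parameter ideals, tight closure equals plus closure \cite{Smi94}. This makes membership decidable, see Section~\ref{sec:decide}. Parameter test ideals of Cohen--Macaulay rings can be computed as well \cite{Kat08}. For homogeneous ideals in two-dimensional graded domains over finite fields, Brenner described tight closure by vector bundles and showed that it equals plus closure \cite{Bre05,Bre06}. On the negative side, tight closure does not commute with localization \cite{BM10}, and Hilbert--Kunz multiplicities can be irrational \cite{Bre13}; see also \cite{Tru26}. But these results do not exclude an algorithm.

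To exclude one, we have to make a ring carry out a computation. Machines are easily written as systems of binomial equations \cite{MM82}. However, tight closure only sees the reduced irreducible components of a ring. For a binomial ideal these are toric, and the machine is lost. So we need to store many relations in a domain. Ajit \cite{Aji26} recently proved that the test module of a Cartier algebra acting on an ideal is the test module of one map. His method places finitely many maps in independent directions of $F_*^eR$ and adds them up, as in Lagrange interpolation. We use this method to store a whole matrix of Frobenius-linear maps in one polynomial. The result is the following.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $W\subseteq\N$ be recursively enumerable. There are a normal domain $R=\Fp[X_0,\ldots,X_d]/(H)$ and elements $f_1,\ldots,f_d$ generating an ideal primary to $\fn=(X_0,\ldots,X_d)$, with the following property. From $m\in\N$ one can compute an integer $L_m\geq1$ and elements $g_m,z_m\in\fn$ such that $I_m=(f_1^{L_m},\ldots,f_d^{L_m},g_m)$ satisfies
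\[
 z_m\in I_m^*\quad\Longleftrightarrow\quad m\notin W.
\]
\end{theorem}

The ring does not depend on $m$. From now on in this introduction, $R$ is the ring attached to the halting set $W$.

\begin{corollary}\label{cor:undecidable}
No algorithm decides whether $z\in I^*$, for $z\in R$ and $\fn$-primary ideals $I\subseteq R$ given by $d+1$ generators. This problem is $\Pi^0_1$-complete. For $\fn$-primary ideals given by $d=\dim R$ generators it is decidable.
\end{corollary}

In particular, no algorithm computes generators of $I^*$ from generators of $I$. The number of generators in the corollary is optimal.

The example of Brenner and Monsky \cite{BM10} separates tight closure from plus closure over a field with a transcendental element. As a by-product we get examples with finite residue field, in every characteristic.

\begin{corollary}\label{cor:plus}
For infinitely many $m$, the element $z_m$ lies in the tight closure of $I_m$ but not in its plus closure, both in $R$ and in $R_\fn$.
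\end{corollary}

Fix a test element $b$ of $R$. For an $\fn$-primary ideal $I$, let $e(I)$ be the least $e$ such that every $z$ with $bz^{p^n}\in I^{[p^n]}$ for all $n\leq e$ lies in $I^*$. It exists because $R/I$ is a finite set. If $p^e$ is a test exponent for $b$ and $I$ in the sense of \cite{HH00}, then $e(I)\leq e$.

\begin{corollary}\label{cor:exponent}
\begin{enumerate}[label=(\alph*)]
\item There is no computable function $\phi$ with $e(I)\leq\phi(\ell(R/I))$ for all $\fn$-primary ideals $I$.
\item No algorithm decides whether two $\fn$-primary ideals of $R$ have the same Hilbert--Kunz multiplicity.
\end{enumerate}
\end{corollary}

Section~\ref{sec:background} collects standard facts. Section~\ref{sec:matrices} encodes a machine by a matrix, and Section~\ref{sec:one} replaces this matrix by a polynomial. Section~\ref{sec:hypersurface} proves Theorem~\ref{thm:main}. Section~\ref{sec:applications} proves the corollaries.

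\subsection{Idea of the proof}

We work in modules of inverse polynomials, where Frobenius $F$ multiplies all exponents by $p$.

\emph{A matrix which runs a machine.} We store a counter with value $n\leq K$ as the monomial $x^n\bar x^{K-n}$. Adding or subtracting $1$ is then a binomial relation of fixed degree. The counter is zero exactly when the monomial is divisible by $\bar x^K$. If $K$ is a multiple of $p^j$, then $\bar x^K$ is a Frobenius power. This leads to a fixed matrix $B$ and two vectors $\zeta,\eta$ depending on $m$. The vector $BF^j\zeta$ is a multiple of $BF^j\eta$ exactly when the machine survives a certain multiple of $p^j$ steps (Proposition~\ref{prop:machine}). We call $j$ the level. It matters that Frobenius is applied to the vectors and not to $B$. Still, both sequences can be produced by iterating one operator $AF$, for a larger matrix $A$. Its extra coordinates serve as memory for $F^j\zeta$ and $F^j\eta$.

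\emph{One polynomial.} Here we use the idea of \cite[Proposition~3.6]{Aji26}, on the Matlis dual side. We give each coordinate its own direction $\epsilon_\sigma$. For each entry $A_{\sigma\tau}$ there is a monomial which sends $F\epsilon_\tau$ to $\epsilon_\sigma$ and kills all other $F\epsilon_{\tau'}$. We multiply each entry by its monomial and add up. This leads to a polynomial $h$ such that $h^{p-1}F$ acts as $AF$ (Proposition~\ref{prop:interpolation}). Ajit gets enough directions by passing to a high power of Frobenius. We need the first power, so we get them by adding variables.

\emph{Making the computation count.} Tight closure in the hypersurface $h=0$ does not see this computation, since one fixed monomial kills all of it. So we use the Rees algebra of $(h,c^p)$ instead, where $c$ is a variable which kills the memory. Tight closure there tests all products $h^{q-i}c^{pi}$ at once (Lemma~\ref{lem:ideals}). For $q=p^n$ and $i=p^{n-j}$, the power of $h$ moves the computation to level $j$ and the power of $c$ erases the memory. A failure at one level gives a failure for all large $q$, which no test element can repair.

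\emph{All levels at once.} If the machine never halts, each level has a solution. But we need one solution for all levels $j\leq n$. So we interpolate again. Two more variables give monomials $\lambda_j$, each of which selects level $j$ and kills the others. The sum of the solutions, weighted by these monomials, solves every level (Proposition~\ref{prop:levels}).

Our ring has large dimension and a non-isolated singularity, and its equation depends on $p$. We prove nothing about tight closure in characteristic $0$.

\subsection{Conventions}

Polynomial rings have finitely many variables and coefficients in $\Fp$. The letter $q$ denotes a power of $p$. The plus closure of an ideal $I$ in a domain $R$ is $I^+=IR^+\cap R$, where $R^+$ is the integral closure of $R$ in an algebraic closure of its fraction field. A decision problem is $\Pi^0_1$-complete if its negative instances are recursively enumerable and the complement of every recursively enumerable set reduces to it computably.

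\subsection*{Attribution}

The interpolation comes from \cite{Aji26}. Musta\c{t}\u{a} and Yoshida \cite{MY09} used a basis of $F^e_*R$ in a related way, to write any ideal as the test ideal of a principal ideal. Testing a counter for zero by a complementary counter is a device from Mayr and Meyer \cite{MM82}. The operator $H^{p-1}F$ goes back to Fedder \cite{Fed83}. The condition in Lemma~\ref{lem:ideals} is a relative of the $\mathfrak a$-tight closure of Hara and Yoshida \cite{HY03}, who also connected that notion with Rees algebras.

\section{Background}\label{sec:background}

The material in this section is standard. We include the short proofs in the form we need.

\subsection{Inverse polynomials}

For a polynomial ring $P$, let $E_P$ be the $\Fp$-vector space spanned by the Laurent monomials with all exponents negative. The ring $P$ acts by multiplication, where a monomial with some exponent $\geq0$ is read as $0$. This is the injective hull of the residue field at the origin. Let $F:E_P\to E_P$ be the $\Fp$-linear map which multiplies all exponents by $p$. It satisfies $F(s\xi)=s^pF(\xi)$ for $s\in P$. We let $F$ act on $E_P^r$ coordinatewise. If $P=P_0\otimes P_1$, then $E_P=E_{P_0}\otimes E_{P_1}$, compatibly with $F$.

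\begin{lemma}\label{lem:flat}
Let $\xi,\xi'\in E_P^r$.
\begin{enumerate}[label=(\alph*)]
\item $\Ann(F\xi)=(\Ann\xi)^{[p]}$.
\item If $F\xi'\in P\cdot F\xi$, then $\xi'\in P\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ run over the monomials of $P$ with all exponents $<p$. Looking at exponents modulo $p$, we see that $E_P^r=\bigoplus_\mu\mu F(E_P^r)$ and that each map $\mu F$ is injective. Write $s\in P$ as $\sum_\mu\mu s_\mu^p$. Then $sF\xi=\sum_\mu\mu F(s_\mu\xi)$. So $sF\xi=0$ if and only if all $s_\mu$ kill $\xi$, which is (a). If $sF\xi=F\xi'$, the component $\mu=1$ gives $s_1\xi=\xi'$, which is (b).
\end{proof}

The next lemma lets us discard auxiliary variables.

\begin{lemma}\label{lem:extract}
Let $P=P_0\otimes P_1$. Let $\xi_0,\ldots,\xi_l\in E_{P_0}^r$ and $\theta_0,\ldots,\theta_l\in E_{P_1}$, with $\theta_0\neq0$. If $\xi_0\otimes\theta_0\in\sum_{\nu\geq1}P(\xi_\nu\otimes\theta_\nu)$, then $\xi_0\in\sum_{\nu\geq1}P_0\xi_\nu$.
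\end{lemma}

\begin{proof}
Choose an $\Fp$-linear form $\varphi$ on $E_{P_1}$ with $\varphi(\theta_0)=1$. The map $\mathrm{id}\otimes\varphi$ sends $\xi_0\otimes\theta_0$ to $\xi_0$. It sends $P(\xi_\nu\otimes\theta_\nu)$ into $P_0\xi_\nu$.
\end{proof}

\subsection{Test elements}

A test element of a domain $R$ is an element $b\neq0$ such that $bz^q\in I^{[q]}$ for all ideals $I$, all $z\in I^*$ and all $q$. The proof of Theorem~\ref{thm:main} uses one result from tight closure theory.

\begin{theorem}[{\cite[Theorem~3.4]{HH89}}]\label{thm:test}
Let $R$ be an $F$-finite Noetherian domain and let $0\neq c\in R$. If $R_c$ is regular, then some power of $c$ is a test element.
\end{theorem}

\subsection{Counter machines}

A counter machine has finitely many counters, with values in $\N$, and finitely many states. One state is initial and one is halting. Every non-halting state $\sigma$ carries one instruction of the following two kinds.
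\begin{itemize}
\item[(inc)] Add $1$ to counter $i$ and go to state $\sigma'$.
\item[(dec)] If counter $i$ is positive, subtract $1$ from it and go to $\sigma'$. Otherwise go to $\sigma''$.
\end{itemize}
A configuration consists of a state and the values of all counters. Each step executes one instruction. On input $N$, the machine starts in the initial state, with $N$ in the first counter and $0$ in the others. For every recursively enumerable set $W\subseteq\N$, some counter machine halts on input $m$ exactly when $m\in W$ \cite[Chapter~11]{Min67}.

Frobenius will multiply our input by $q$. So we need a machine which undoes this quickly.

\begin{lemma}\label{lem:input}
Let $W\subseteq\N$ be recursively enumerable. There is a counter machine with the following property. Let $m\in\N$ and $M=pm+1$. If $m\notin W$, the machine does not halt on any input $Mq$. If $m\in W$, it halts on input $Mq$ within $10Mq+\theta_m$ steps, where $\theta_m$ does not depend on $q$.
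\end{lemma}

\begin{proof}
We put a loop in front of a machine for $W$. One round replaces the value $N$ of the first counter by $\lfloor N/p\rfloor$. To do so, it empties the first counter and adds $1$ to the second after every $p$ subtractions. It keeps the remainder in its state. Then it moves the second counter back to the first. This takes $N+3\lfloor N/p\rfloor+2\leq5N$ steps if $N\geq1$. If the remainder is $0$, we begin another round. Otherwise we start the machine for $W$.

On input $Mq$, the rounds begin with the values $Mq,Mq/p,\ldots,M$. The last one has remainder $1$ and quotient $m$. Together they take at most $10Mq$ steps.
\end{proof}

\section{Matrices}\label{sec:matrices}

From here until the end of Section~\ref{sec:hypersurface} we fix $p$, a recursively enumerable set $W$, and a machine as in Lemma~\ref{lem:input}.

\subsection{Running a machine}

\begin{proposition}\label{prop:machine}
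There are a polynomial ring $P$ and an $r\times(l+1)$ matrix $B$ over $P$, in which two of the variables $a_1,a_2$ do not occur, with the following property. From $m\in\N$ one can compute $\zeta,\eta\in E_P^{l+1}$ such that
\[
 m\notin W\quad\Longleftrightarrow\quad BF^j\zeta\in P\cdot BF^j\eta\ \text{ for all }j\geq1.
\]
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
Suppose the machine has $k$ counters and $r$ states. Put
\[
 P_0=\Fp[t,x_1,\bar x_1,\ldots,x_k,\bar x_k],
\]
and let $P_0^r$ have a basis $\be_\sigma$ indexed by the states. Fix $m$ and put $M=pm+1$. To each instruction we attach pairs $(b,\mu)$, consisting of a vector $b\in P_0^r$ and a monomial $\mu$:
\begin{align*}
 \text{(inc):}&\quad(\bar x_i\be_\sigma-tx_i\be_{\sigma'},\ 1),\\
 \text{(dec):}&\quad(x_i\be_\sigma-t\bar x_i\be_{\sigma'},\ 1)\quad\text{and}\quad(\be_\sigma-t\be_{\sigma''},\ \bar x_i^{12M}).
\end{align*}
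List all these pairs as $(b_\nu,\mu_\nu)$ for $1\leq\nu\leq l$. There is a (dec) instruction, so $l\geq2$. With $\sigma_0$ the initial state, put
\[
 b_0=\be_{\sigma_0},\qquad\mu_0=x_1^M\bar x_1^{11M}\prod_{i\geq2}\bar x_i^{12M}.
\]
The vectors $b_\nu$ do not depend on $m$. Let $\mathfrak b\subseteq P_0$ be the ideal generated by $t^{11M}$ and all $x_i^{13M}$ and $\bar x_i^{13M}$.

\begin{claim}\label{cl:run}
The machine performs at least $11Mq$ steps on input $Mq$ if and only if
\begin{equation}\label{eq:member}
 \mu_0^qb_0\in\sum_{\nu\geq1}P_0\,\mu_\nu^qb_\nu+\mathfrak b^{[q]}P_0^r.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:run}]
Put $K=12Mq$. Call a configuration $\gamma=(\sigma;n_1,\ldots,n_k)$ admissible if all $n_i\leq K$. In that case put
\[
 [\gamma]=\prod_ix_i^{n_i}\bar x_i^{K-n_i}\,\be_\sigma.
\]
Then $\mu_0^qb_0=[\gamma_0]$, where $\gamma_0$ is the starting configuration for the input $Mq$.

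Grade $P_0^r$ by $\N^k$, so that the $i$th degree is the total degree in $x_i$ and $\bar x_i$. Every $\mu_\nu^qb_\nu$ is homogeneous. The monomials of degree $(K,\ldots,K)$ are the $t^e[\gamma]$, with $e\geq0$ and $\gamma$ admissible. In this degree, the monomial multiples of the $\mu_\nu^qb_\nu$ with $\nu\geq1$ are exactly the vectors
\begin{equation}\label{eq:step}
 t^e[\gamma]-t^{e+1}[\gamma'],
\end{equation}
where $\gamma,\gamma'$ are admissible and one step leads from $\gamma$ to $\gamma'$. Indeed, $\bar x_i$ divides $[\gamma]$ when $n_i<K$, and $x_i$ divides it when $n_i>0$. Finally, $\bar x_i^K$ divides it only when $n_i=0$.

Suppose the machine performs $11Mq$ steps, and let $\gamma$ be the configuration reached. During these steps no counter exceeds $Mq+11Mq=K$. So \eqref{eq:step} connects $[\gamma_0]$ to $t^{11Mq}[\gamma]$, which lies in $\mathfrak b^{[q]}P_0^r$. This proves \eqref{eq:member}.

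Suppose instead that it halts after $\theta<11Mq$ steps. Define an $\Fp$-linear form $\varphi$ on $P_0^r$ as follows. Put $\varphi(t^e[\gamma])=1$ if $e\leq\theta$ and the machine, started at $\gamma$, halts after exactly $\theta-e$ steps. Let $\varphi$ vanish on all other monomials. Then $\varphi$ kills the vectors \eqref{eq:step} and everything of degree different from $(K,\ldots,K)$. It also kills $\mathfrak b^{[q]}P_0^r$, since $11Mq>\theta$ and $13Mq>K$. But $\varphi([\gamma_0])=1$. So \eqref{eq:member} fails.
\end{proof}

Next we merge the $l$ generators in \eqref{eq:member} into one. Put $P=P_0[a_1,\ldots,a_l]$, and let $B$ be the matrix with columns $b_0,\ldots,b_l$. Put
\[
 \omega_0=t^{-11M}\prod_i(x_i\bar x_i)^{-13M}\in E_{P_0},\qquad
 \theta_0=(a_1\cdots a_l)^{-1},\qquad\theta_\nu=a_\nu^{-1}\theta_0\quad(1\leq\nu\leq l),
\]
and
\[
 \zeta=(\mu_0\omega_0\otimes\theta_0,\,0,\ldots,0),\qquad
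 \eta=(0,\,\mu_1\omega_0\otimes\theta_1,\ldots,\mu_l\omega_0\otimes\theta_l).
\]

\begin{claim}\label{cl:merge}
For $q=p^j$, \eqref{eq:member} holds if and only if $BF^j\zeta\in P\cdot BF^j\eta$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:merge}]
Put $\xi_\nu=\mu_\nu^qb_\nu F^j\omega_0\in E_{P_0}^r$. The annihilator of $F^j\omega_0$ is $\mathfrak b^{[q]}$. So \eqref{eq:member} says that $\xi_0\in\sum_{\nu\geq1}P_0\xi_\nu$. We have
\[
 BF^j\zeta=\xi_0\otimes F^j\theta_0,\qquad BF^j\eta=\sum_{\nu\geq1}\xi_\nu\otimes F^j\theta_\nu.
\]
For $\nu,\nu'\geq1$ we have $a_\nu^qF^j\theta_{\nu'}=\delta_{\nu\nu'}F^j\theta_0$. So if $\xi_0=\sum s_\nu\xi_\nu$, then $BF^j\zeta=(\sum s_\nu a_\nu^q)BF^j\eta$. The converse follows from Lemma~\ref{lem:extract}.
\end{proof}

If $m\notin W$, then \eqref{eq:member} holds for every $q$, by Lemma~\ref{lem:input} and Claim~\ref{cl:run}. If $m\in W$, it fails as soon as $Mq>\theta_m$. Now apply Claim~\ref{cl:merge}.
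\end{proof}

\subsection{All levels at once}

Put $P'=P[\alpha,\beta,c]$. We now produce both sequences of Proposition~\ref{prop:machine} by one operator, in such a way that the levels can be solved simultaneously.

\begin{proposition}\label{prop:levels}
There is a $\rho\times\rho$ matrix $A$ over $P'$, with $\rho\geq2$, in which $a_1,a_2$ do not occur and which has the following property. From $m\in\N$ one can compute $\bz,\bg\in E_{P'}^\rho$ such that $\bz_j=(AF)^j\bz$ and $\bg_j=(AF)^j\bg$ satisfy:
\begin{enumerate}[label=(\alph*)]
\item If $m\notin W$, then for every $n\geq0$ there is $s\in P'$ with
\[
 F^{n-j}(c\,\bz_j)=s\,F^{n-j}(c\,\bg_j)\qquad\text{for all }0\leq j\leq n.
\]
\item If $m\in W$, then $c^{p+1}\bz_j\notin P'\bg_j$ for some $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
We use four blocks of coordinates, of sizes $l+1$, $l+1$, $r$ and $r$. The first two are the memory. Put
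\[
 A=\begin{pmatrix}
 (\alpha\beta c)^{p-1}&0&0&0\\
 0&\alpha^{2p-2}c^{p-1}&0&0\\
 (\alpha\beta)^{p-1}B&\alpha^{2p-3}\beta B&0&0\\
 0&0&1&0
 \end{pmatrix},
\]
where a scalar stands for that multiple of an identity matrix. With $\zeta,\eta$ from Proposition~\ref{prop:machine}, put
\[
 \bz=(\zeta\otimes\alpha^{-1}\beta^{-1}c^{-1},0,0,0),\qquad
 \bg=(0,\eta\otimes\alpha^{-2}\beta^{-1}c^{-1},0,0).
\]
For $j\geq1$ put
\[
 \hat\zeta_j=BF^j\zeta\otimes\alpha^{-1}\beta^{-1}c^{-p},\qquad
 \hat\eta_j=BF^j\eta\otimes\alpha^{-3}\beta^{1-p^j}c^{-p},
\]
and put $\hat\zeta_j=\hat\eta_j=0$ for $j\leq0$. Induction on $j\geq0$ gives
\begin{equation}\label{eq:orbit}
\begin{aligned}
 \bz_j&=\bigl(F^j\zeta\otimes\alpha^{-1}\beta^{-1}c^{-1},\ 0,\ \hat\zeta_j,\ F\hat\zeta_{j-1}\bigr),\\
 \bg_j&=\bigl(0,\ F^j\eta\otimes\alpha^{-2}\beta^{-p^j}c^{-1},\ \hat\eta_j,\ F\hat\eta_{j-1}\bigr).
\end{aligned}
\end{equation}

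For $j\geq1$ put $\lambda_j=\alpha^2\beta^{p^j-2}$. These monomials play the role of Lagrange polynomials.

\begin{claim}\label{cl:lagrange}
We have $\lambda_j\hat\eta_j=BF^j\eta\otimes\alpha^{-1}\beta^{-1}c^{-p}$. If $1\leq i,j\leq n$ and $i\neq j$, then $\lambda_j^{p^{n-j}}F^{n-i}\hat\eta_i=0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:lagrange}]
The first assertion is immediate. In the second product, the exponents of $\alpha$ and $\beta$ are
\[
 2p^{n-j}-3p^{n-i}\qquad\text{and}\qquad p^{n-i}-2p^{n-j}.
\]
The first is nonnegative if $i>j$, and the second is nonnegative if $i<j$.
\end{proof}

(a) Let $m\notin W$. For each $j\geq1$ choose $s_j\in P$ with $BF^j\zeta=s_jBF^j\eta$. Then $\hat\zeta_j=s_j\lambda_j\hat\eta_j$. Put
\[
 s=\sum_{j=1}^n(s_j\lambda_j)^{p^{n-j}}.
\]
By Claim~\ref{cl:lagrange}, $F^{n-i}\hat\zeta_i=sF^{n-i}\hat\eta_i$ for all $i\leq n$. Since $c$ kills the first two blocks in \eqref{eq:orbit}, we have
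\[
 F^{n-j}(c\,\bz_j)=c^{p^{n-j}}\bigl(0,0,F^{n-j}\hat\zeta_j,F^{n-j+1}\hat\zeta_{j-1}\bigr),
\]
and likewise for $\bg_j$. This proves (a).

(b) Let $m\in W$. Choose $j\geq1$ with $BF^j\zeta\notin P\cdot BF^j\eta$. Suppose that $c^{p+1}\bz_{j+1}\in P'\bg_{j+1}$. The last block gives
\[
 F(BF^j\zeta)\otimes\alpha^{-p}\beta^{-p}c^{p+1-p^2}\in P'\cdot F\hat\eta_j.
\]
The monomial on the left is nonzero, because $p^2>p+1$. So $F(BF^j\zeta)\in P\cdot F(BF^j\eta)$ by Lemma~\ref{lem:extract}. This contradicts the choice of $j$, by Lemma~\ref{lem:flat}(b).
\end{proof}

\section{One polynomial}\label{sec:one}

Here $P'$ can be any polynomial ring and $A=(A_{\sigma\tau})$ any $\rho\times\rho$ matrix over it. Put
\[
 T=P'[u_1,\ldots,u_\rho,y_0,\ldots,y_{p-2}],\qquad u=u_1\cdots u_\rho,\qquad y=y_0\cdots y_{p-2}.
\]
The directions are the inverse monomials $\epsilon_\sigma=u_\sigma^{-1}u^{-1}y^{-1}$, for $1\leq\sigma\leq\rho$. They define an injective $P'$-linear map
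\[
 \iota:E_{P'}^\rho\longrightarrow E_T,\qquad\iota(\xi_1,\ldots,\xi_\rho)=\sum_\sigma\xi_\sigma\otimes\epsilon_\sigma.
\]

\begin{proposition}[{cf.~\cite[Proposition~3.6]{Aji26}}]\label{prop:interpolation}
Let $h'\in(u_1^{2p},\ldots,u_\rho^{2p})T$, and put
\[
 \Pi=\sum_{\sigma,\tau}A_{\sigma\tau}\,\frac{u^{p-1}u_\tau^p}{u_\sigma},\qquad
 h=-y_0^{p-1}\Pi+\sum_{i=1}^{p-2}y_i^{p-1}+h'.
\]
Then the following hold for $\xi,\xi'\in E_{P'}^\rho$.
\begin{enumerate}[label=(\alph*)]
\item $h^{p^j-1}F^j\iota(\xi)=\iota\bigl((AF)^j\xi\bigr)$ for all $j\geq0$.
\item If $\iota(\xi')\in T\cdot\iota(\xi)$, then $\xi'\in P'\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
We first check that the monomials in $\Pi$ are dual to the directions.

\begin{claim}\label{cl:dual}
For all $\sigma,\tau,\tau'$ we have $y^{p-1}(u^{p-1}u_\tau^p/u_\sigma)\cdot F\epsilon_{\tau'}=\delta_{\tau\tau'}\epsilon_\sigma$.
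\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:dual}]
As a Laurent monomial, the product is $u_\tau^pu_{\tau'}^{-p}\epsilon_\sigma$. If $\tau\neq\tau'$, the exponent of $u_\tau$ in it is at least $p-2\geq0$. So it is zero in the module of inverse polynomials.
\end{proof}

Let $\mathfrak c\subseteq T$ be the ideal generated by all $y_i^p$ and all $u_\sigma^{2p}$. It kills $F\iota(\xi)$.

\begin{claim}\label{cl:power}
We have $h^{p-1}\equiv y^{p-1}\Pi$ modulo $\mathfrak c$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:power}]
We can omit $h'$, which lies in $\mathfrak c$. Then $h$ is a sum of $p-1$ terms, namely $-y_0^{p-1}\Pi$ and the $y_i^{p-1}$. The square of each term lies in $\mathfrak c$, as $2(p-1)\geq p$. So in $h^{p-1}$ only the product of all the terms survives. Its coefficient is $(p-1)!=-1$.
\end{proof}

The two claims give
\[
 h^{p-1}F\iota(\xi)=\sum_{\sigma,\tau}A_{\sigma\tau}F(\xi_\tau)\otimes\epsilon_\sigma=\iota(AF\xi).
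\]
Since $(h^{p-1}F)^j=h^{p^j-1}F^j$, this proves (a).

For (b), grade $T$ and $E_T$ by total degree in the variables $u_\sigma$ and $y_i$. All $\epsilon_\sigma$ have the same degree. So in an equation $\iota(\xi')=s\,\iota(\xi)$ we can replace $s$ by its part of degree $0$, which lies in $P'$. Now use that $\iota$ is $P'$-linear and injective.
\end{proof}

\section{Hypersurfaces}\label{sec:hypersurface}

\subsection{The ring}

Apply Proposition~\ref{prop:interpolation} to the matrix $A$ of Proposition~\ref{prop:levels}, with
\[
 h'=a_1u_1^{2p}+a_2u_2^{2p}.
\]
This term serves only to make the ring normal. Put
\[
 S=T[w,w'],\qquad H=w'h-wc^p,\qquad R=S/(H),\qquad d=\dim R.
\]
Let $\fn$ be the ideal generated by all variables. Let $f_1,\ldots,f_d$ be the list consisting of $w-c$, $w'$ and the variables of $T$ other than $c$. None of these objects depends on $m$.

\begin{lemma}\label{lem:ring}
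The ring $R$ is a normal domain, $R_c$ is regular, and $(f_1,\ldots,f_d)R$ is $\fn$-primary.
\end{lemma}

\begin{proof}
The variables $a_1,a_2$ occur in $h$ only through $h'$. In particular, $c$ does not divide $h$. So $H$ is a linear form in $w,w'$ with coprime coefficients, and it is irreducible.

Its partial derivatives with respect to $w,w',a_1,a_2$ are $-c^p$, $h$, $w'u_1^{2p}$ and $w'u_2^{2p}$. So the singular locus lies in $V(c,h,w')\cup V(c,u_1,u_2)$. This set is contained in $V(c)$ and has codimension $3$ in $\Spec S$. Hence $R_c$ is regular and $R$ is regular in codimension $1$. As a hypersurface, $R$ is Cohen--Macaulay. So it is normal.

Every term of $h$ is divisible by some $u_\sigma$ or $y_i$. Therefore $R/(f_1,\ldots,f_d)\cong\Fp[c]/(c^{p+1})$.
\end{proof}

\subsection{The ideals}

\begin{lemma}\label{lem:ideals}
Let $m\in\N$, with $\bz,\bg$ as in Proposition~\ref{prop:levels}. One can compute $L\geq1$ and $g,z\in\fn$ such that $I=(f_1^L,\ldots,f_d^L,g)R$ has the following property. For $b\in T$ and $q=p^n$, we have $bz^q\in I^{[q]}$ if and only if there is $s\in T$ with
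\begin{equation}\label{eq:rees}
 h^{q-1-i}c^{pi}\bigl(b\,F^n\iota(\bz)-s\,F^n\iota(\bg)\bigr)=0\qquad\text{for all }0\leq i<q.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tilde z=\iota(\bz)\otimes(ww')^{-1}$ and $\tilde g=\iota(\bg)\otimes(ww')^{-1}$ in $E_S$. Both are killed by $w$ and $w'$, hence by $H$. Choose $L\geq2$ such that $\fn^L$ kills both. By Lemma~\ref{lem:ring}, $J=(f_1^L,\ldots,f_d^L,H)\subseteq S$ is an $\fn$-primary complete intersection. So $S/J$ is Gorenstein, and the submodule $(0:_{E_S}J)$ is generated by one element $\omega$ with $\Ann\omega=J$. Write $\tilde z=z\omega$ and $\tilde g=g\omega$, with $z,g\in S$. The module $(0:_{E_S}J)$ is a finite set which can be listed. So $\omega$, $z$ and $g$ can be computed. Since $L\geq2$, we have $w'\notin J$. But $w'z$ and $w'g$ lie in $J$, so $z,g\in\fn$.

By Lemma~\ref{lem:flat}(a), $\Ann(F^n\omega)=(f_1^{Lq},\ldots,f_d^{Lq},H^q)$. As $f_1^{Lq},\ldots,f_d^{Lq},H$ is a regular sequence,
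\[
 \Ann(H^{q-1}F^n\omega)=(f_1^{Lq},\ldots,f_d^{Lq},H).
\]
Also $H^{q-1}F^n\tilde z=z^qH^{q-1}F^n\omega$, and likewise for $g$. So $bz^q\in I^{[q]}$ if and only if
\begin{equation}\label{eq:dual}
 b\,H^{q-1}F^n\tilde z=s\,H^{q-1}F^n\tilde g\qquad\text{for some }s\in S.
\end{equation}

Now $H^{q-1}=H^q/H=\sum_{i=0}^{q-1}(w'h)^{q-1-i}(wc^p)^i$. Hence
\[
 H^{q-1}F^n\tilde z=\sum_{i=0}^{q-1}h^{q-1-i}c^{pi}F^n\iota(\bz)\otimes w^{i-q}(w')^{-1-i},
\]
and likewise for $\tilde g$. Both elements are homogeneous of degree $-q-1$ in $w,w'$. Since $b\in T$, we can replace $s$ in \eqref{eq:dual} by its part of degree $0$, which lies in $T$. Comparing the coefficients of the monomials $w^{i-q}(w')^{-1-i}$ turns \eqref{eq:dual} into \eqref{eq:rees}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\setcounter{claim}{0}
Take $R$ and $f_1,\ldots,f_d$ as above. Given $m$, let $L_m,g_m,z_m$ be the $L,g,z$ of Lemma~\ref{lem:ideals}, so that $I_m=I$. Let $q=p^n$ and $0\leq e\leq n$. Applying $F^e$ to Proposition~\ref{prop:interpolation}(a) gives
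\begin{equation}\label{eq:level}
 h^{q-p^e}F^n\iota(\bz)=F^e\iota(\bz_{n-e}),\qquad h^{q-p^e}F^n\iota(\bg)=F^e\iota(\bg_{n-e}).
\end{equation}

\begin{claim}\label{cl:in}
If $m\notin W$, then $c^pz^q\in I^{[q]}$ for all $q$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:in}]
Let $q=p^n$. Take $s\in P'$ from Proposition~\ref{prop:levels}(a), and put $\delta=F^n\iota(\bz)-sF^n\iota(\bg)$. For $0\leq e\leq n$, \eqref{eq:level} gives
\[
 h^{q-p^e}c^{p^e}\delta=F^e\iota(c\,\bz_{n-e})-sF^e\iota(c\,\bg_{n-e}).
\]
The right side is $\sum_\sigma\xi_\sigma\otimes F^e\epsilon_\sigma$, where the $\xi_\sigma$ are the coordinates of $F^e(c\,\bz_{n-e})-sF^e(c\,\bg_{n-e})$. So it is zero, by the choice of $s$.

Let $0\leq i<q$, and let $e\geq0$ be minimal with $p^e\geq i+1$. Then $e\leq n$, and
\[
 q-1-i\geq q-p^e,\qquad p(i+1)\geq p^e.
\]
So $h^{q-1-i}c^{p(i+1)}\delta=0$. This is \eqref{eq:rees} for $b=c^p$, with $c^ps$ in place of $s$. Now apply Lemma~\ref{lem:ideals}.
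\end{proof}

\begin{claim}\label{cl:out}
If $z\in I^*$, then $c^{p+1}\bz_j\in P'\bg_j$ for all $j\geq0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:out}]
By Lemma~\ref{lem:ring} and Theorem~\ref{thm:test}, some power $c^N$ is a test element. Fix $j$. Choose $e$ with $p^e\geq N$, and put $n=j+e$ and $q=p^n$. We have $c^Nz^q\in I^{[q]}$. So \eqref{eq:rees} holds for $b=c^N$. We use it for $i=p^e-1$. By \eqref{eq:level} it gives
\[
 c^{p^{e+1}-p+N}F^e\iota(\bz_j)\in T\cdot F^e\iota(\bg_j).
\]
The exponent of $c$ is at most $(p+1)p^e$. Therefore $F^e\iota(c^{p+1}\bz_j)\in T\cdot F^e\iota(\bg_j)$. Applying Lemma~\ref{lem:flat}(b) $e$ times, we get $\iota(c^{p+1}\bz_j)\in T\cdot\iota(\bg_j)$. Proposition~\ref{prop:interpolation}(b) finishes the proof.
\end{proof}

If $m\notin W$, then $z\in I^*$ by Claim~\ref{cl:in}, since $c\neq0$ in $R$. If $m\in W$, then $z\notin I^*$ by Claim~\ref{cl:out} and Proposition~\ref{prop:levels}(b).
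\end{proof}

\section{Applications}\label{sec:applications}

In this section $W$ is the halting set. So every recursively enumerable set reduces to $W$, and $\N\setminus W$ is not recursively enumerable. Let $R$, $I_m$ and $z_m$ be as in Theorem~\ref{thm:main}. Fix a test element $b$ of $R$.

\subsection{Decidability}\label{sec:decide}

Tight closure and plus closure have finite certificates on opposite sides. We recall this well-known observation. An ideal is always given by a list of generators.

\begin{lemma}\label{lem:enumerate}
The pairs $(I,z)$ with $z\notin I^*$ are recursively enumerable. So are the pairs with $z\in I^+$.
\end{lemma}

\begin{proof}
We have $z\notin I^*$ if and only if $bz^q\notin I^{[q]}$ for some $q$. For each $q$, Gr\"obner bases decide this.

Let $I=(g_1,\ldots,g_k)$. Then $z\in I^+$ if and only if there are monic polynomials $Q_1,\ldots,Q_k$ in one variable over $R$ such that
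\[
 R\longrightarrow R[Y_1,\ldots,Y_k]\Big/\Bigl(Q_1(Y_1),\ldots,Q_k(Y_k),\ z-\sum_ig_iY_i\Bigr)
\]
is injective. Indeed, if $z=\sum g_iY_i$ has a solution in $R^+$, take integral equations for it. Conversely, if the map is injective, its target is a finite extension of $R$. The quotient by a prime lying over $0$ then embeds in $R^+$. For each choice of the $Q_i$, elimination decides injectivity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
The ideals $I_m$ are $\fn$-primary and have $d+1$ generators. By Theorem~\ref{thm:main}, $\N\setminus W$ reduces to the membership problem. By Lemma~\ref{lem:enumerate}, its negative instances are recursively enumerable. So it is $\Pi^0_1$-complete, and in particular undecidable.

An $\fn$-primary ideal $I$ with $d$ generators is a parameter ideal. Smith \cite{Smi94} proved that $I^*=I^+$ for parameter ideals in locally excellent domains of characteristic $p$. So we can run both enumerations of Lemma~\ref{lem:enumerate}, and exactly one of them will list $(I,z)$.
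\end{proof}

\subsection{Plus closure}

Tight closure of an ideal primary to a maximal ideal commutes with localization at that maximal ideal \cite[Proposition~4.14]{HH90}. Plus closure commutes with every localization. So for $\fn$-primary ideals it makes no difference whether we work in $R$ or in $R_\fn$.

\begin{proof}[Proof of Corollary~\ref{cor:plus}]
The set $\{m:z_m\in I_m^+\}$ is recursively enumerable by Lemma~\ref{lem:enumerate}. Since $I_m^+\subseteq I_m^*$, it is contained in $\{m:z_m\in I_m^*\}=\N\setminus W$. The latter set is not recursively enumerable. So the two sets differ in infinitely many elements.
\end{proof}

\subsection{Test exponents and multiplicities}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
(a) The length $\ell(R/I_m)$ can be computed from $m$. If $\phi$ existed, we could decide $z_m\in I_m^*$ by checking $bz_m^{p^n}\in I_m^{[p^n]}$ for $n\leq\phi(\ell(R/I_m))$. This would decide $W$.

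(b) The ring $R_\fn$ is excellent and normal, so its completion is a domain. In such a ring, ideals $I\subseteq I'$ primary to the maximal ideal have the same Hilbert--Kunz multiplicity if and only if $I'\subseteq I^*$ \cite[Theorem~8.17]{HH90}. So $\eHK(I_m)=\eHK(I_m+(z_m))$ if and only if $m\notin W$.
\end{proof}

\subsection{Further questions}

The dimension of our ring grows with the size of a universal counter machine. We made no attempt to keep it small.

\begin{question}
What is the smallest dimension of a finitely generated domain over $\Fp$ in which tight closure is undecidable? Can such a ring have an isolated singularity?
\end{question}

Our ring is Gorenstein, so its test ideal is given by a single map and can be computed. For a general normal domain, \cite[Theorem~1.1]{Aji26} shows that the big test ideal is the image of one map $F_*^sR\to R$. But it gives no bound on $s$.

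\begin{question}
Is there an algorithm which computes the big test ideal of a normal finitely generated domain over $\Fp$? Is membership in Frobenius closure, or in plus closure, decidable?
\end{question}

\end{document}
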